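# Planar capillary Stokes drops with large data: universal regularity and classification of singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a simply connected planar viscous drop moving under surface tension, with no smallness or symmetry assumption. At each positive time its Riemann map satisfies analytic bounds that do not depend on the initial shape. Either the drop exists forever and converges to a disc at the sharp exponential rate, or it becomes singular before an explicit time that depends only on its area. In the second case it converges to an analytically parametrized curve with finitely many self-tangencies and cusps, and every cusp has order at least 5/2. Both kinds of singularity occur. We also construct global solutions from a scale-critical class of initial domains that includes fractals of infinite perimeter.

## 1. Introduction

A *drop* is a bounded domain in $\mathbb C$ whose boundary is a $C^\infty$ Jordan curve. We consider smooth families of drops satisfying

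$$
\begin{aligned}
&\mu\Delta u=\nabla p,\qquad \operatorname{div}u=0 &&\text{in }\Omega_t,\\
&\big(\mu(\nabla u+\nabla u^{\top})-pI\big)n=-\sigma\kappa n,\qquad V=u\cdot n&&\text{on }\partial\Omega_t .
\end{aligned}\tag{1.1}
$$

Here $n$ is the outer normal, $V$ is the normal velocity, and $\kappa$ is the curvature, positive for a disc. Area is conserved. We scale so that

$$|\Omega_t|=\pi,\qquad \mu=1,\qquad \sigma=2.$$

The unit of time is then $2\mu\sigma^{-1}\sqrt{|\Omega_0|/\pi}$ in the original variables. Solutions are determined up to time-dependent rigid motions, and we work in a frame fixed in Section 2.

### Known results

Matioc and Prokert [MP] proved local well-posedness of (1.1) for unbounded graphs in $H^s$, $3/2<s<2$. Their solution is global *provided* its $H^s$ norm stays bounded. For bounded drops, local existence, and global existence for small smooth perturbations of a ball, are known from work of Prokert [P], Günther–Prokert [GP] and Friedman–Reitich [FR]. The two-phase results [PS, BM] are likewise local in time or perturbative.

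For large data there are the exact rational solutions of Hopper [H] and Richardson [R1, R2]. Richardson [R2] found that such a solution can pass through a cusped state. For the Navier–Stokes equations with surface tension, Giga and Gu [GG] construct splash singularities by choosing the initial velocity, a freedom that (1.1) does not offer.

To my knowledge, no regularity estimate up to the maximal time, and no description of the possible singularities, was known for general large data.

### Results

Let $\mathbb D$ be the unit disc and $\mathbb T=\partial\mathbb D$. Let $[0,T)$ be the maximal interval of existence of the solution starting from a drop $\Omega_0$. Write its Riemann map as

$$f(\zeta,t)=\sum_{k\ge1}a_k(t)\zeta^k,\qquad a_1>0 .$$

Any point of $\Omega_0$ may be taken as the initial origin.

**Theorem 1 (universal regularity).** *For every $\tau>0$ there are $C_\tau<\infty$ and $r_\tau<1$, depending only on $\tau$, such that every solution satisfies*

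$$|a_{k+1}(t)|\le C_\tau r_\tau^{\,k}\qquad(k\ge0,\ \tau\le t<T).$$

*Moreover, the perimeter of $\Omega_t$ is at most $2\pi\coth t$.*

**Theorem 2 (dichotomy).** *For every initial drop, exactly one of the following holds.*

**(a)** *$T=\infty$ and $f(\zeta,t)\to\zeta$. For $t\ge35$ the boundary lies within $Ce^{-2t}$ of a unit circle, and $\|\kappa-1\|_\infty\le Ce^{-2t}$. The constant $C$ is absolute, and the exponent is sharp.*

**(b)** *$T<35$. As $t\uparrow T$, the maps $f(\cdot,t)$ converge uniformly on a neighbourhood of $\overline{\mathbb D}$ to a map $f_T$ that is univalent in $\mathbb D$. The boundary of $f_T(\mathbb D)$ is a regular analytic curve outside a finite, nonempty set. Each point of this set is one of the following:*

- *a splash point, where two regular analytic arcs touch to finite order;*
- *an inward cusp, whose width at distance $x$ from the tip is asymptotic to $cx^{j+1/2}$, with $c>0$ and an integer $j\ge2$.*

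*The curvature stays bounded as $t\uparrow T$ if and only if there is no cusp.*

Thus the ordinary $3/2$-cusp never forms. Also, a drop that survives until time 35 survives forever, however long or convoluted it was initially. The number 35 is not optimized.

The next theorem uses the scale-invariant quantity

$$\beta(f)=\sup_{\mathbb D}\,(1-|\zeta|^2)\,|f''/f'| .$$

**Theorem 3 (global solutions from critical data).** *There is an absolute constant $\varepsilon_0>0$ with the following property. Let $f_0$ map $\mathbb D$ conformally onto a domain $\Omega_0$ of area $\pi$, with $f_0(0)=0$, $f_0'(0)>0$ and $\beta(f_0)\le\varepsilon_0$. If $\Omega_0$ is smooth, then $T=\infty$. Without any smoothness assumption, there is a smooth solution on $(0,\infty)$ with $f(\cdot,t)\to f_0$ uniformly as $t\downarrow0$.*

For example, take $\log f_0'=\text{const}+\delta\sum_k\zeta^{2^k}$ with $\delta>0$ small. This Bloch function has no finite radial limits, so $f_0'$ is not in the Hardy space $H^1$. Hence $\Omega_0$ has infinite perimeter, that is, infinite energy.

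**Theorem 4 (sharpness).** *There is an analytic drop that develops cusps of order exactly $5/2$ at time $T$. There is also a nonempty $C^\infty$-open set of drops that end in a splash with bounded curvature.*

The cusp phenomenon in Theorem 4 is due to Richardson [R2]. We give an exact example and verify that it is embedded before the singular time.

All results concern bounded, simply connected drops. We do not treat the unbounded geometry of [MP] or continuation after contact. We do not claim uniqueness for the rough data in Theorem 3.

### Method

Miranda's maximum principle for biharmonic functions [M], applied to the Airy stress function, shows that every material arc of the boundary shrinks. This gives a maximum principle for $|f'|$, and then a bound on $|f'|$ independent of the data.

The harmonic moments of the drop are transported by a Loewner flow. This is a form of the equations of Hopper [H] and Cummings–Howison–King [CHK]. The bound on $|f'|$ makes that flow strictly contracting, which yields Theorem 1. Finally, the moment map remains invertible at cusped domains. This lets us follow the solution all the way to the singular time.

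**Notation.** We write $\langle g\rangle$ for the mean of $g$ over $\mathbb T$, and $dm$ for area measure divided by $\pi$. A dot denotes $\partial_t$. An *immersion* is a holomorphic $f$, smooth on $\overline{\mathbb D}$, with $f(0)=0$, $f'(0)>0$ and $f'\ne0$ on $\overline{\mathbb D}$. It is an *embedding* if it is injective on $\overline{\mathbb D}$.

## 2. The stress function

For a drop $\Omega$, let $\phi$ be the smooth solution of

$$\Delta^2\phi=0\ \text{ in }\Omega,\qquad \phi=0,\quad\partial_n\phi=1\ \text{ on }\partial\Omega .$$

Put $q=\frac12\Delta\phi$, and choose a holomorphic $F$ with $\operatorname{Re}F'=q$. Let $\mathbf t$ be the unit tangent. Since $\nabla\phi=n$ on the boundary, the Hessian there satisfies

$$\phi_{\mathbf{tt}}=\kappa,\qquad \phi_{n\mathbf t}=0,\qquad \phi_{nn}=2q-\kappa .$$

Identify vectors with complex numbers and set

$$u=\nabla\phi-F,\qquad p=2q .$$

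Then $\operatorname{div}u=0$ and $\Delta u=\nabla p$. The stress is $2(\nabla^2\phi-\Delta\phi\,I)$, whose boundary traction is $-2\kappa n$. So $(u,p)$ solves the Stokes problem in (1.1). By the energy identity, that solution is unique up to an infinitesimal rigid motion, which is exactly the freedom in $F$. The law of motion is therefore

$$V=1-F\cdot n. \tag{2.1}$$

Green's formula gives

$$\int_{\partial\Omega}h\,ds=2\int_\Omega qh\qquad\text{for harmonic }h. \tag{2.2}$$

For a Riemann map $f$ of $\Omega$, define $R(f(\zeta))=\frac12(1-|\zeta|^2)|f'(\zeta)|$. Then $|dz|/R$ is the hyperbolic metric, and $\Delta\log R=-R^{-2}$. By Koebe's theorem, $R/2\le\operatorname{dist}(\cdot,\partial\Omega)\le2R$.

**Lemma 2.1.** *For every drop, $q\ge\kappa$ on $\partial\Omega$ and $|\phi|\le R$ in $\Omega$.*

*Proof.* Miranda's function $P=|\nabla\phi|^2-\phi\Delta\phi$ satisfies

$$\Delta P=2|\nabla^2\phi|^2-(\Delta\phi)^2\ge0,$$

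and $P=1$ on $\partial\Omega$. Hence $P\le1$ in $\Omega$. On the boundary it follows that

$$0\le\partial_nP=2\phi_{nn}-\Delta\phi=2(q-\kappa).$$

For the second claim we use Ahlfors' proof of the Schwarz lemma. The ratio $|\phi|/R$ tends to 1 at the boundary. At an interior maximum greater than 1 we would have

$$0\ge\Delta\log\frac{|\phi|}R=\frac1{R^2}-\frac P{\phi^2}\ge\frac1{R^2}-\frac1{\phi^2}>0,$$

which is impossible. ∎

The stretching rate of the boundary is $\mathbf t\cdot\partial_su=\kappa-q$. So the first inequality says that material arcs never lengthen.

**The frame.** By (2.1), the boundary moves outward with unit speed relative to the vector field $-F$. The flow $\Psi_t$ of $-F$ therefore maps $\Omega_0$ into $\Omega_t$. We move the origin along one trajectory of this flow, and rotate the frame, so that

$$F(0,t)=0,\qquad F'(0,t)\in\mathbb R .$$

On $\mathbb T$ we have $n=\zeta f'/|f'|$. Thus (2.1) says that the holomorphic function $(\dot f+F\circ f)/(\zeta f')$ has real part $\rho:=1/|f'|$ on $\mathbb T$. This function is real at 0. Hence (1.1) is equivalent to

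$$\dot f=\zeta Gf'-F\circ f,\qquad G(\zeta)=\frac1{2\pi}\int_{\mathbb T}\frac{\xi+\zeta}{\xi-\zeta}\,\rho(\xi)\,|d\xi| . \tag{2.3}$$

Let $\Phi_{\tau,t}:\mathbb D\to\mathbb D$ be the flow of $\dot\zeta=-\zeta G(\zeta,t)$ from time $\tau$ to time $t\geq\tau$. Put $\Phi_t=\Phi_{0,t}$. These maps are univalent and fix 0. By (2.3),

$$f(\Phi_t(\zeta),t)=\Psi_t(f_0(\zeta)). \tag{2.4}$$

## 3. Moments and local theory

We pair a holomorphic function $h=\sum h_k\zeta^k$ with a sequence $M=(M_k)_{k\ge0}$ by $[h,M]=\sum h_kM_k$. We use two scales of sequence spaces.

- For an integer $s\ge2$, $\mathcal H^s$ has norm $\|M\|_s^2=\sum\binom{k+2s}{k}|M_k|^2$. It is dual to the Bergman space with weight $2s(1-|\zeta|^2)^{2s-1}dm$.
- For $\lambda>1$, $\mathcal A_\lambda$ has squared norm $\sum\lambda^{2k}|M_k|^2$. It is dual to the Hardy space of the disc $|\zeta|<1/\lambda$.

Define $S_H$ by $[h,S_HM]=[Hh,M]$. Its norm is at most $\sup_{\mathbb D}|H|$ on $\mathcal H^s$, and at most $\sup_{|\zeta|\le1/\lambda}|H|$ on $\mathcal A_\lambda$.

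We identify a function $X=\sum_{k\ge1}x_k\zeta^k$ with the sequence $\hat X=(\bar x_{k+1})_{k\ge0}$. Then $[h,\hat X]=\int_{\mathbb D}h\overline{X'}\,dm$. The *moment map* is

$$\mathcal M(f)=S_{f'}\hat f,\qquad\text{that is,}\qquad[h,\mathcal M(f)]=\int_{\mathbb D}h\,|f'|^2\,dm .$$

**Lemma 3.1.** *Let $f'(0)>0$. Assume either that $f\in\mathcal H^s$ and $f'\ne0$ on $\overline{\mathbb D}$, or that $f\in\mathcal A_\lambda$ and $f'\neq0$ in the open disc. Then, in the corresponding space, $D\mathcal M(f)$ is a real-linear isomorphism from $\{X'(0)\in\mathbb R\}$ onto $\{M_0\in\mathbb R\}$.*

*Proof.* We have $D\mathcal M(f)X=S_{f'}\hat X+S_{X'}\hat f$. The first operator has inverse $S_{1/f'}$. The second is compact, because $X\mapsto X'$ is compact into the relevant supremum norm. So the sum has index zero. Restricting both the domain and the target to the stated real hyperplanes preserves the index. It remains to prove injectivity.

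Suppose $D\mathcal M(f)X=0$, and put $g=\operatorname{Re}(X'/f')$. Then $\int hg|f'|^2dm=0$ for every $h$ harmonic near $\overline{\mathbb D}$. Take $h(\zeta)=g(r\zeta)$ with $r<1$.

We have $|f'(\zeta)|\le C|f'(r\zeta)|$ uniformly in $r$. To see this, factor out the finitely many zeros $\xi\in\mathbb T$ of $f'$ and use $|\zeta-\xi|\le2|r\zeta-\xi|$. The integrands are therefore uniformly bounded. Letting $r\uparrow1$ gives $\int g^2|f'|^2dm=0$. So $X'=icf'$ with $c$ real, and $X'(0)\in\mathbb R$ forces $c=0$. ∎

Let $H$ be holomorphic and smooth on $\overline{\mathbb D}$. Then $2\operatorname{Re}\big((\zeta Hf')'\,\overline{f'}\big)=\operatorname{div}(|f'|^2\zeta H)$. Integration by parts gives

$$[h,D\mathcal M(f)(\zeta Hf')]=-[\zeta Hh',\mathcal M(f)]+2\big\langle h|f'|^2\operatorname{Re}H\big\rangle. \tag{3.1}$$

By (2.2),

$$[h,D\mathcal M(f)(F\circ f)]=2\int h\,(q\circ f)|f'|^2dm=2\langle h|f'|\rangle .$$

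For $H=G$ the two boundary terms agree. By Lemma 3.1, a smooth path of embeddings therefore solves (2.3) if and only if $M=\mathcal M(f)$ solves

$$\frac d{dt}[h,M]=-[\zeta Gh',M],\qquad\text{that is,}\qquad \dot M_k=-k\sum_{l\ge0}G_lM_{k+l}. \tag{3.2}$$

Equation (3.2) also makes sense for immersions.

**Proposition 3.2.** *Every immersion $f_0$ is the initial value of a unique maximal smooth path of immersions solving (3.2). For bounded holomorphic $h$, this solution satisfies*

$$\int_{\mathbb D}h\,|f'(\cdot,t)|^2dm=\int_{\mathbb D}(h\circ\Phi_t)\,|f_0'|^2dm. \tag{3.3}$$

*If it exists on $[0,t_1]$, then so do the solutions with data $\mathcal H^3$-close to $f_0$, and they are uniformly close to it in $\mathcal H^2\subset C^1(\overline{\mathbb D})$.*

*Proof.* First let $G$ be any continuous path of bounded holomorphic functions with $\operatorname{Re}G>0$. The formula

$$[h,M(t)]=[h\circ\Phi_t,M(0)]$$

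defines a solution of the linear equation (3.2). By Littlewood's subordination theorem, composition with $\Phi_{\tau,t}$ is a contraction on each radially weighted Bergman space. Hence

$$\|M(t)\|_s\le\|M(0)\|_s,\qquad\|\dot M(t)\|_s\le C_s\|G\|_\infty\|M(0)\|_{s+1}. \tag{3.4}$$

Let $\tilde M$ be a solution with coefficient $\tilde G$, bounded in $\mathcal H^3$. Since $\partial_\tau(h\circ\Phi_{\tau,t})=\zeta G\,(h\circ\Phi_{\tau,t})'$, we have

$$[h,\tilde M(t)]-[h\circ\Phi_t,\tilde M(0)]=\int_0^t\big[\zeta(G-\tilde G)(h\circ\Phi_{\tau,t})',\tilde M(\tau)\big]\,d\tau .$$

By duality,

$$\|M(t)-\tilde M(t)\|_2\le\|M(0)-\tilde M(0)\|_2+C\int_0^t\|G-\tilde G\|_\infty\|\tilde M\|_3\,d\tau. \tag{3.5}$$

By Lemma 3.1, $\mathcal M$ has a smooth local inverse on a small closed $\mathcal H^2$-ball $B$ about $\mathcal M(f_0)$. The resulting map $M\mapsto f\mapsto G$ is Lipschitz from $B$ to $L^\infty$, since $\rho$ depends smoothly on $f$ in the Sobolev space $W^{1,2}(\mathbb T)$.

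Given a continuous path in $B$, form $G$ and solve the linear equation. By (3.4) and (3.5), this operation is a contraction on a time interval that depends only on $B$ and $\|M(0)\|_3$. This proves local existence, uniqueness and (3.3). Iterating (3.5) gives the stability statement.

By (3.4) and the identity $\hat f=S_{1/f'}M$, the solution is continuous in every $\mathcal H^s$. Equation (3.2) and Lemma 3.1 then give smoothness in time. ∎

The solution of (1.1) is this path, for as long as it consists of embeddings. In particular, if $T<\infty$, then $f(\cdot,t)$ cannot converge smoothly to an embedding as $t\uparrow T$.

## 4. Universal estimates

### 4.1 The perimeter

Let $2\pi\ell(t)$ be the perimeter, so that $\ell=\langle|f'|\rangle$. By (2.1), and by (2.2) with $h=q$,

$$2\pi\dot\ell=\int_{\partial\Omega}(\kappa-q)\,ds=2\pi-2\int_\Omega q^2 .$$

Taking $h=1$ in (2.2) gives $\int_\Omega q=\pi\ell$, so $\int_\Omega q^2\ge\pi\ell^2$. Thus $\dot\ell\le1-\ell^2$, and

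$$\ell(t)\le\coth t. \tag{4.1}$$

### 4.2 The derivative of the Riemann map

Let $A(t)=\max_{\overline{\mathbb D}}|f'|$. This function is locally Lipschitz, and $A\ge1$ because the area is $\pi$. Differentiating (2.3) gives

$$\partial_t\log f'=G\,(1+\zeta f''/f')+\zeta G'-F'\circ f. \tag{4.2}$$

Let $\xi\in\mathbb T$ be a maximum point of $|f'|$. There $1+\xi f''/f'$ is real and equals $\kappa|f'|$. The real part of (4.2) at $\xi$ is therefore $\kappa-q+\partial_r\operatorname{Re}G$. Lemma 2.1 and Poisson's formula give, for almost every $t$,

$$\frac d{dt}\log A\le-2\Big\langle\frac{\rho-1/A}{|\zeta-\xi|^2}\Big\rangle\le0. \tag{4.3}$$

The same inequality holds for Tong's tangential Peskin equation, for which he proved a bound of the form $\exp(C/t)$ [T]. We give a short derivation of the bound we need.

Fix $t_0>0$ and put $\ell_0=\coth t_0$. Let $t\ge t_0$, and suppose $x=\log(A/\ell_0)>0$. Define $r\in(0,1)$ by $1-r^2=e^{-x}$. Apply Parseval's identity to $(1-r\zeta)^{-1/2}$, using $4^{-k}\binom{2k}k\ge(4k)^{-1/2}$. This gives

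$$\big\langle|\zeta-r\xi|^{-1}\big\rangle\ge1+\sum_{k\ge1}\frac{r^{2k}}{4k}=1+\frac x4 .$$

We also have $|\zeta-r\xi|^2\ge r|\zeta-\xi|^2$ and $\langle1/\rho\rangle\le\ell_0$. By Cauchy–Schwarz,

$$\Big\langle\frac{\rho-1/A}{|\zeta-\xi|^2}\Big\rangle\ge r\Big\langle\frac{\rho-1/A}{|\zeta-r\xi|^2}\Big\rangle\ge r\Big(\frac{(1+x/4)^2}{\ell_0}-\frac1{A(1-r^2)}\Big)=\frac{r\,x(x+8)}{16\ell_0}.$$

Since $r\ge r^2\ge x/(1+x)$, we obtain $\dot x\le-x^2/(8\ell_0)$. Hence

$$A(t)\le\coth t_0\cdot\exp\Big(\frac{8\coth t_0}{t-t_0}\Big)\qquad(0<t_0<t<T). \tag{4.4}$$

### 4.3 Proof of Theorem 1

The function $g=\log(A/|f'|)$ is harmonic and nonnegative. Harnack's inequality gives $g(\zeta)\ge\frac12g(0)(1-|\zeta|)$. So if $g(0)>0$,

$$1=A^2\int e^{-2g}dm\le2A^2\int_0^1e^{-g(0)(1-s)}ds\le\frac{2A^2}{g(0)} .$$

Thus $g(0)\le 2A^2$. Using Harnack's inequality again, we get

$$\frac1{|f'(\zeta)|}\le\exp\Big(2A^2\frac{1+|\zeta|}{1-|\zeta|}\Big). \tag{4.5}$$

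Since $\operatorname{Re}G\ge1/A$, the Loewner flow satisfies

$$|\Phi_t|\le r(t):=\exp\Big(-\int_0^t\frac{d\tau}{A(\tau)}\Big).$$

Now take $h=\zeta^k/f'(\zeta,t)$ in (3.3):

$$\overline{a_{k+1}(t)}=\int_{\mathbb D}\frac{\Phi_t^{\,k}}{f'(\Phi_t,t)}\,|f_0'|^2dm. \tag{4.6}$$

The measure $|f_0'|^2dm$ has total mass 1. Therefore

$$|a_{k+1}(t)|\le r(t)^k\exp\Big(2A(t)^2\,\frac{1+r(t)}{1-r(t)}\Big). \tag{4.7}$$

By (4.4) with $t_0=t/2$, $A(t)$ is bounded by a universal decreasing function of $t$. So $r(t)\le r_\tau<1$ for $t\ge\tau$, with $r_\tau$ universal. Together with (4.1) and (4.7), this proves Theorem 1. ∎

### 4.4 Large times

Taking $t_0=2$ in (4.4) gives $A(t)<2$ for $t\ge15$. Hence $r(t)\le e^{-(t-15)/2}$ for such $t$. For $t\ge35$, (4.7) yields

$$\sum_{k\ge2}k|a_k|\le e^{8.001}\sum_{k\ge1}(k+1)e^{-10k}<0.3 .$$

Since $\sum k|a_k|^2=1$, we have $a_1>0.95$. Consequently

$$\operatorname{Re}f'\ge\tfrac12\quad\text{on }\overline{\mathbb D}\qquad(t\ge35). \tag{4.8}$$

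Any map satisfying (4.8) is an embedding. If $35\le T<\infty$, the same computation applies to any limit of $f(\cdot,t)$ as $t\uparrow T$.

Now suppose $T=\infty$. In (4.3) use $|\zeta-\xi|\le2$ and $\langle\rho\rangle\ge1/\ell\ge\tanh t$. For $t\ge15$ this gives

$$\dot A\le-\tfrac12(A-1)+(1-\tanh t).$$

So $A\le1+Ce^{-t/2}$, and then $r(t)\le Ce^{-t}$, with absolute constants. By (4.7), for $t\ge35$ we have $a_2=O(e^{-t})$, $a_1=1+O(e^{-2t})$, and

$$f(\zeta,t)=\frac{\zeta}{1-a_2\zeta}+O(e^{-2t})\qquad(|\zeta|\le2).$$

The Möbius map on the right sends $\mathbb T$ to a circle of radius $(1-|a_2|^2)^{-1}$. This proves the estimates in Theorem 2(a).

For sharpness, take $f_0=a_1\zeta+a_3\zeta^3$ with $a_3\neq0$ small. The solution is global by Theorem 3, proved below. By (3.3) and symmetry, it remains an odd cubic. Its moment $M_2=a_1\bar a_3$ satisfies $\dot M_2=-2G(0)M_2$, where $G(0)=1+O(e^{-t})$. Hence $|a_3|\asymp e^{-2t}$.

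## 5. The singular time

Assume $T<\infty$. We prove Theorem 2(b). In this section $t\in[T/2,T)$, and constants may depend on the solution. Put $r=r_{T/2}$ and fix $1<\lambda<\lambda'<1/r$.

### 5.1 Convergence

We first show that

$$\int_0^TG(0,t)\,dt<\infty. \tag{5.1}$$

Suppose not. Then $\Phi_t'(0)=\exp\big(-\int_0^tG(0,\tau)\,d\tau\big)\to0$. By Koebe's growth theorem, $\Phi_t\to0$ pointwise. By (4.5), (4.6) and dominated convergence, $a_k\to0$ for each $k\ge2$. Theorem 1 then gives $f'\to1$ uniformly. So $G(0,t)\to1$, which contradicts the divergence of the integral.

By Theorem 1, the maps $f(\cdot,t)$ form a relatively compact set in $\mathcal A_\lambda$. By Hurwitz's theorem, every map in its closure is univalent in $\mathbb D$. Lemma 3.1 therefore gives

$$\|D\mathcal M(f(\cdot,t))^{-1}\|_{\mathcal A_\lambda\to\mathcal A_\lambda}\le C. \tag{5.2}$$

By (3.3) we have $|M_k|\le r^k$, and positivity of $\rho$ gives $|G_l|\le2G(0)$. So (3.2) gives $|\dot M_k|\le Ckr^kG(0)$. By (5.2), $\|\dot f\|_{\mathcal A_\lambda}\le CG(0)$.

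It follows from (5.1) that $f(\cdot,t)$ converges in $\mathcal A_\lambda$ to a map $f_T$, univalent in $\mathbb D$. By Section 3, $f_T$ is not an embedding. By (4.8), $T<35$.

### 5.2 The limiting shape

Let $\Omega_T=f_T(\mathbb D)$ and $z\in\partial\Omega_T$. A preimage $\xi\in\mathbb T$ of $z$ with multiplicity $j$ contributes to $\Omega_T$ an asymptotic sector of angle $j\pi$ at $z$. By univalence, the multiplicities add up to at most 2. So either $z$ is a regular point, or one of the following cases occurs.

*Two simple preimages.* After a rigid motion, the complement of $\Omega_T$ near $z$ is $\{g_-(x)\le y\le g_+(x)\}$. Here $g_-\le g_+$ are real analytic and tangent at 0.

*One double preimage $\xi$.* Taylor expansion gives

$$f_T(\xi e^{i\theta})-z=-\tfrac12\xi^2f_T''(\xi)\Big(\theta^2+\tfrac i3\Big(3+\frac{\xi f_T'''(\xi)}{f_T''(\xi)}\Big)\theta^3+O(\theta^4)\Big).$$

After a similarity and a change of parameter, the boundary is the curve $(s^2,g(s))$. Here $g$ is real analytic, and

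$$g(s)=\tfrac b3s^3+O(s^4),\qquad b=\operatorname{Re}\Big(3+\frac{\xi f_T'''(\xi)}{f_T''(\xi)}\Big).$$

The domain lies above the branch $s>0$ and below the branch $s<0$. Univalence forces the gap $g(\sqrt x)-g(-\sqrt x)$ to be nonnegative. In particular, $b\ge0$.

In both cases, either the gap vanishes identically near $z$, or all other nearby boundary points are regular. The set of points where the gap vanishes identically is thus both open and closed in the connected set $\partial\Omega_T$. It does not contain a boundary point farthest from the origin, so it is empty.

Hence the singular points are isolated, and there are finitely many. Each contact has finite order. Each cusp has width asymptotic to $cx^{j+1/2}$ for some integer $j\ge1$, and $j=1$ exactly when $b>0$.

### 5.3 Ordinary cusps cannot form

Let $\xi_1,\dots,\xi_N$ be the zeros of $f_T'$ on $\mathbb T$. They are simple. For $t$ near $T$, the function $f'(\cdot,t)$ has simple zeros $\zeta_j(t)\to\xi_j$, with $\delta_j=|\zeta_j|-1>0$.

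Fix small disjoint arcs $I_j$ centred at the points $\xi_j$. On $I_j$ we have $\rho(\xi)\asymp|\xi-\zeta_j|^{-1}$, and outside these arcs $\rho$ is bounded. Therefore

$$L_j:=\frac1{2\pi}\int_{I_j}\rho\,|d\xi|\asymp\log\frac1{\delta_j},\qquad\delta_jL_j\le C .$$

Define

$$G^j=\frac{\zeta_j+\zeta}{\zeta_j-\zeta},\qquad H=G-\sum_jL_jG^j,\qquad Y=\dot f-\sum_jL_j\,\zeta G^jf' .$$

For $\xi\in\mathbb T$ we have $|\xi^{-l}-\zeta_j^{-l}|\le l|\xi-\zeta_j|$. So the Taylor coefficients of $H$ satisfy $|H_l|\le C(1+l)$. The functions $p_j=f'/(\zeta-\zeta_j)$ are holomorphic and uniformly bounded on $|\zeta|\le\lambda'$. By (3.1) and (3.2),

$$\big(D\mathcal M(f)Y\big)_k=-k\sum_lH_lM_{k+l}-2\sum_jL_j(|\zeta_j|^2-1)\big\langle\zeta^k|p_j|^2\big\rangle=O(kr^k)+O\big((\lambda')^{-k}\big).$$

Also, $Y'(0)$ is real. By (5.2), $Y$ is bounded in $\mathcal A_\lambda$.

Differentiating $f'(\zeta_i(t),t)=0$ gives $\dot\zeta_i=-\dot f'(\zeta_i)/f''(\zeta_i)$. At the point $\zeta_i$,

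$$(\zeta G^if')'=-3\zeta_if''-\zeta_i^2f''',\qquad(\zeta G^jf')'=\zeta_iG^jf''\quad(j\ne i).$$

Put $b_i(t)=\operatorname{Re}\big(3+\zeta_if'''(\zeta_i)/f''(\zeta_i)\big)$. We obtain

$$\frac d{dt}\log|\zeta_i|=L_ib_i(t)+\sum_{j\ne i}L_j\frac{|\zeta_i|^2-|\zeta_j|^2}{|\zeta_i-\zeta_j|^2}+O(1)\ \ge\ L_ib_i(t)-C .$$

If $b_i(T)>0$, the right side tends to $+\infty$. This is impossible, because $|\zeta_i|>1$ and $|\zeta_i|\to1$. So $b=0$ at every cusp, and every cusp has order at least $5/2$.

Finally, $\kappa=|f'|^{-1}\operatorname{Re}(1+\zeta f''/f')$ on $\mathbb T$. This stays bounded if $f_T'$ has no zero on $\mathbb T$. Otherwise $\kappa\asymp-\delta_i^{-2}$ at $\zeta=\zeta_i/|\zeta_i|$. This completes the proof of Theorem 2. ∎

## 6. Global solutions from critical data

In this section all constants are absolute, and $d$ denotes hyperbolic distance. We use two classical facts.

- Becker [B]: if $\beta(f)\le\frac12$, then $f$ is univalent and extends to a quasiconformal homeomorphism of $\mathbb C$ with complex dilatation at most $\frac12$.
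- The image is then a quasidisc, and (see [GH])

$$d(a,b)\le C\log\Big(1+\frac{|a-b|}{\min(R(a),R(b))}\Big). \tag{6.1}$$

The definition of $\beta$ gives

$$\Big|\log\Big|\frac{f'(\zeta)}{f'(w)}\Big|\Big|\le\frac{\beta(f)}2\,d(\zeta,w),\qquad\text{where}\quad e^{d(\zeta,w)}\le\frac{4|1-\bar w\zeta|^2}{(1-|\zeta|^2)(1-|w|^2)} . \tag{6.2}$$

If $\beta(f)\le\frac12$ and the area is $\pi$, it follows that $|f'(0)|\asymp1$ and $|f'|\le C(1-|\zeta|)^{-1/4}$. If such an $f$ is also holomorphic near $\overline{\mathbb D}$, it is an embedding, since a zero of $f'$ on $\mathbb T$ would force $\beta(f)\ge2$.

### 6.1 Trajectories move away from the boundary

For $a\in\Omega$, let $f_a$ be the Riemann map centred at $a$, and put $g(a)=\langle1/|f_a'|\rangle$. Evaluate (4.2) at $\zeta=0$, in the frame that follows $a$. This shows that along each trajectory of $\Psi_t$,

$$\dot R=R\,(g-q). \tag{6.3}$$

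**Lemma 6.1.** *There are $\eta\in(0,\frac12]$ and $R_0>0$ with the following property. For every drop of area $\pi$ with $\beta(f)\le\eta$, we have $R(g-q)\ge\frac14$ wherever $R\le R_0$.*

*Proof.* Suppose the inequality fails at points $f_j(w_j)$, where $\beta(f_j)\to0$ and $R\to0$. By (6.2), $|w_j|\to1$. After a rotation we may assume $w_j>0$. The quantity $R(g-q)$ is invariant under similarities. So we may evaluate it at the origin of $Z_j(\mathbb D)$, where

$$Z_j(\zeta)=\frac{f_j\big(\frac{\zeta+w_j}{1+w_j\zeta}\big)-f_j(w_j)}{(1-w_j^2)f_j'(w_j)} .$$

At that point $R=\frac12$. By (6.2), $Z_j\to Z=\zeta/(1+\zeta)$ locally uniformly. The image of $Z$ is the half-plane $y:=\frac12-\operatorname{Re}z>0$.

For each $r<1$, subharmonicity gives

$$g_j(0)\ge\big\langle|Z_j'(r\zeta)|^{-1}\big\rangle\to1+r^2 .$$

Hence $\liminf g_j(0)\ge2$.

By Lemma 2.1, a subsequence of the stress functions converges, smoothly on compact sets, to a biharmonic function $\phi$ on the half-plane with $|\phi|\le y$. Its Kelvin transform $(\phi\circ Z)/|Z'|$ is biharmonic in $\mathbb D$ and bounded by $\frac12(1-|\zeta|^2)$.

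Write this transform in Almansi form as $h_0+\frac12(1-|\zeta|^2)h_1$, with $h_0$ and $h_1$ harmonic. Letting $|\zeta|\to1$ in each angular Fourier coefficient shows that $h_0=0$. So $|h_1|\le1$, and $\phi=y\cdot h_1\circ Z^{-1}$. The Schwarz lemma for harmonic functions gives

$$|q(0)|\le|\nabla h_1(0)|\le4/\pi .$$

Along the subsequence, $\liminf R(g-q)\ge1-2/\pi>\frac14$. This is a contradiction. ∎

### 6.2 The a priori estimate

**Proposition 6.2.** *There is an absolute constant $C_*\ge1$ with the following property. If $t_1<\min(T,35)$ and $\beta(f(\cdot,t))\le\eta$ on $[0,t_1]$, then $\beta(f(\cdot,t))\le C_*\beta(f_0)$ on $[0,t_1]$.*

*Proof.* **Step 1: the vector field.** Lemma 2.1 and interior estimates for biharmonic functions give $|q|\le C/R$ and $|F''|=|\nabla q|\le C/R^2$. Thus $|F'(0)|=|q(0)|\le C$, and

$$|(F'\circ f)'(w)|\le\frac{C}{(1-|w|)^2|f'(w)|}.$$

For $w$ on the radius $[0,\zeta]$, (6.2) gives

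$$|f'(w)|\ge c|f'(\zeta)|\Big(\frac{1-|\zeta|}{1-|w|}\Big)^{1/4}.$$

Integrating along this radius yields $|F'|\le C/R$. Hence

$$|F(a)-F(b)|\le C\,d(a,b).$$

**Step 2: the flow.** By (6.3) and Lemma 6.1, every $a\in\Omega_0$ satisfies

$$R(\Psi_t(a))\ge\min(t/4,R_0)\ge ct. \tag{6.4}$$

Put $D(t)=|\Psi_t(a)-\Psi_t(b)|$. Combining Step 1, (6.1) and $\log(1+x)\le\sqrt x$, we get

$$|F(\Psi_t(a))-F(\Psi_t(b))|\le C\sqrt{D(t)/t}.$$

So $\big|\frac d{dt}\sqrt D\big|\le C/\sqrt t$. Taking $b=0$ also gives $|\dot\Psi_t(a)|\le C/\sqrt t$, since the domains are uniformly bounded. Integration gives

$$|a-b|\le2|\Psi_t(a)-\Psi_t(b)|+Ct,\qquad|\Psi_t(a)-a|\le C\sqrt t. \tag{6.5}$$

**Step 3: the transported measure.** Fix $t$ and write $f=f(\cdot,t)$. Let $\nu$ be the image of $|f_0'|^2dm$ under $\Phi_t$. Let $E\subset\mathbb D$ be a hyperbolic ball of radius 1, and put $\delta=\operatorname{diam}f(E)$. By Koebe's theorem, $R\asymp\delta$ on $f(E)$, and $m(f(E))\asymp\delta^2$.

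If $\nu(E)>0$, then (6.4) gives $t\le C\delta$. By (6.5), the set $\Psi_t^{-1}(f(E))$ then has diameter at most $C\delta$. By (2.4),

$$\nu(E)\le C\delta^2\le C\int_E|f'|^2dm. \tag{6.6}$$

**Step 4: the reproducing formula.** Fix $w\in\mathbb D$ and put

$$h(\zeta)=\frac{2\zeta}{f'(\zeta)(1-\bar w\zeta)^3}.$$

Differentiate Bergman's reproducing formula for $f'$, and then apply (3.3):

$$\overline{f''(w)}=\int h|f'|^2dm=\int(h\circ\Phi_t)\,f_0'\,\overline{f_0'}\,dm=\int(1-|\zeta|^2)\,\frac{h\circ\Phi_t}{\zeta}\,f_0'\,\overline{f_0''}\,dm .$$

The last equality is the identity $\int k\bar v\,dm=\int(1-|\zeta|^2)(k/\zeta)\overline{v'}\,dm$. It holds for holomorphic $k,v$ with $k(0)=0$, as one checks on monomials.

Now use $|\Phi_t(\zeta)|\le|\zeta|$ and $(1-|\zeta|^2)|f_0''|\le\beta(f_0)|f_0'|$. Then sum (6.6) over a cover of $\mathbb D$ by hyperbolic unit balls with bounded overlap. This gives

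$$|f''(w)|\le2\beta(f_0)\int\frac{d\nu}{|f'|\,|1-\bar w\zeta|^3}\le C\beta(f_0)\int\frac{|f'|\,dm}{|1-\bar w\zeta|^3}.$$

By (6.2), the last integral is at most

$$\frac{C|f'(w)|}{(1-|w|^2)^{1/4}}\int\frac{(1-|\zeta|^2)^{-1/4}}{|1-\bar w\zeta|^{5/2}}\,dm\le\frac{C|f'(w)|}{1-|w|^2}.$$

This proves the proposition. ∎

### 6.3 Proof of Theorem 3

Put $\varepsilon_0=\eta/(2C_*)$.

Suppose first that $\Omega_0$ is smooth. By Proposition 6.2 and continuity, $\beta(f(\cdot,t))\le\eta/2$ for $t<\min(T,35)$. If $T$ were finite, Section 5.1 would give $T<35$ and a limit $f_T$, holomorphic near $\overline{\mathbb D}$, with $\beta(f_T)\le\frac12$. This limit would be an embedding, a contradiction. So $T=\infty$.

In general, approximate $f_0$ by the maps $c_jf_0(r_j\zeta)$, where $r_j\uparrow1$ and $c_j\to1$ normalizes the area. These maps also satisfy $\beta\le\varepsilon_0$, so they generate global solutions $f^{(j)}$.

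Fix a compact time interval in $(0,\infty)$. By Theorem 1, the maps $f^{(j)}(\cdot,t)$ lie in a compact subset of some $\mathcal A_\lambda$. Each limit point satisfies either $\beta\le\frac12$ or (4.8), and so is an embedding. Thus $G(0)$ is uniformly bounded. As in Section 5.1, $\dot f^{(j)}$ is then uniformly bounded in $\mathcal A_\lambda$.

A diagonal subsequence converges to a path of embeddings $f$ that solves (3.2) on $(0,\infty)$. It is smooth by Proposition 3.2.

It remains to identify the initial value. By (6.5), each point of $\Omega_0$ lies within $C\sqrt t$ of $\Omega_t$. The bound $|f'|\le C(1-|\zeta|)^{-1/4}$ makes the maps $f(\cdot,t)$ equicontinuous and lets the area pass to limits. So any limit point $\tilde f$ as $t\downarrow0$ maps $\mathbb D$ onto a Jordan domain of area $\pi$ whose closure contains $\Omega_0$. Since $\Omega_0$ is also a Jordan domain of area $\pi$, the two domains coincide. Hence $\tilde f=f_0$. ∎

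## 7. Both singularities occur

We prove Theorem 4. For $0<\alpha<s<1$, consider

$$f(\zeta)=c\,\zeta\,\frac{1-\alpha\zeta^7}{1-s\zeta^7},\qquad c^{-2}=1+(s-\alpha)^2\frac{8-s^2}{(1-s^2)^2}.$$

This choice of $c>0$ gives $M_0=1$.

**The dynamics.** By Green's formula and the residue theorem,

$$[h,\mathcal M(f)]=\frac1{2\pi i}\oint_{\mathbb T}h(\zeta)f(1/\zeta)f'(\zeta)\,d\zeta=m_0h(0)+\frac{1-m_0}7\sum_{\omega^7=s}h(\omega),$$

where $m_0=c^2\alpha/s$. By symmetry, $G$ takes the same positive value at all seven points $\omega$. So, as long as $f$ is an immersion, (3.2) is solved by keeping $m_0$ fixed and setting

$$\dot s=-7s\,G(s^{1/7})\le-7s/A. \tag{7.1}$$

Introduce the parameters

$$v=\frac{1-s}{1+s},\qquad w=\frac{1-\alpha}{1+\alpha},\qquad d=w-v,\qquad\gamma=\frac{7d}2 .$$

Then $v$ increases in time. The conserved quantity $1/m_0$ equals

$$J(v,d)=\frac{1-v}{(1+v)(1-w^2)}\Big((1+w)^2+d^2\,\frac{7+18v+7v^2}{4v^2}\Big),\qquad w=v+d .$$

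At $(v,d)=(\frac37,\frac27)$, direct differentiation gives

$$\partial_v\log J=0,\qquad\partial_v^2\log J=\frac{686}{39},\qquad\partial_d\log J=\frac{245}{39}.$$

Put $\epsilon=v-\frac37$. On the level curve of $J$ through this point,

$$\gamma=1-\tfrac{49}{10}\epsilon^2+O(\epsilon^3). \tag{7.2}$$

**The geometry.** For $0\le\theta\le\pi/7$, let $\Theta(\theta)=\arg f(e^{i\theta})$. Thus $\Theta(0)=0$ and $\Theta(\pi/7)=\pi/7$. Put $x=\cot(7\theta/2)$. Computing $\operatorname{Re}(\zeta f'/f)$ gives

$$\Theta'=\frac{Q(x)}{(1+v^2x^2)(1+w^2x^2)},$$

where

$$Q(x)=(1-\gamma)+(v^2+w^2+\gamma vw-\gamma)x^2+vw(vw+\gamma)x^4 .$$

The modulus $|f(e^{i\theta})|$ has strictly negative derivative on $(0,\pi/7)$. Hence $f'\ne0$ on $\mathbb T$ whenever $\gamma<1$. By dihedral symmetry, $f(\mathbb T)$ is a Jordan curve if $0<\Theta<\pi/7$ on $(0,\pi/7)$. In that case $f$ is univalent.

**A cusp.** We have $d\theta=-\frac27(1+x^2)^{-1}dx$. Integrating along the boundary, with parameters on the curve (7.2), gives

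$$\frac\pi7-\Theta=\frac{2x}7\Big(\frac{49}{10}\epsilon^2+\frac87\epsilon x^2+\frac{192}{2401}x^4+O\big((|\epsilon|+x^2)^3\big)\Big).$$

The quadratic form in $(\epsilon,x^2)$ has discriminant $-\frac{64}{245}$, so it is positive definite. Thus there is $x_0>0$ such that $0<\Theta<\pi/7$ for $0<x\le x_0$ and all small $\epsilon$. For $x\ge x_0$ and small $\epsilon$ we have $Q>0$. So $\Theta$ is monotone on that range, and the same inequalities hold there.

Therefore $f$ is an embedding for all small $\epsilon\ne0$. Start from a small $\epsilon_*<0$. By (7.1), the solution reaches $\epsilon=0$ in finite time, with

$$f_T(\zeta)=c\,\zeta\,\frac{1-\zeta^7/6}{1-2\zeta^7/5}.$$

The derivative $f_T'$ vanishes where $\zeta^7=-1$. Near such a point, the radial distance from the tip is comparable to $x^2$, and the gap is comparable to $x^5$. So the seven cusps have order exactly $5/2$.

**A stable splash.** Start again at $\epsilon_*$, but on a slightly higher level of $J$. The initial map is still an embedding. Since $\partial_dJ>0$, this level curve has $\gamma>1$ at $\epsilon=0$. So it first reaches $\gamma=1$ at some $\epsilon_1\in(\epsilon_*,0)$.

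At $\epsilon_1$ we have $v<\frac37$ and $w<\frac57$. Hence

$$Q(x)=(v^2+vw+w^2-1)x^2+O(x^4)<0$$

for small $x>0$, and so $\Theta>\pi/7$ somewhere.

Choose a time $t_1$ at which $\epsilon$ is slightly below $\epsilon_1$. The solution of (3.2) consists of immersions on $[0,t_1]$. At time $t_1$, some $\zeta\in\mathbb D$ with $0<\arg\zeta<\pi/7$ is mapped to the ray $\arg z=\pi/7$. The reflection of $\zeta$ in that ray has the same image. So $f(\cdot,t_1)$ is not injective in the open disc, and this property is stable under small perturbations.

By Proposition 3.2, every nearby initial embedding also gives a path of immersions on $[0,t_1]$ that is not injective at $t_1$. Each of these drops therefore has $T\le t_1$ and bounded curvature up to time $T$. By Theorem 2, it ends in a splash. ∎
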